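\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\li}{li}

\begin{document}

\title[A uniform prime geodesic theorem]{A uniform prime geodesic theorem for expander covers in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37C30, 37D40, Secondary: 58J50, 11M36, 05C48}
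\keywords{closed geodesics, Ruelle zeta function, expander graphs, transfer operators}

\begin{abstract}
Let $M$ be a closed Riemannian manifold of negative curvature, of any dimension and with no pinching assumption. We prove a prime geodesic theorem for the finite covers $M'$ of $M$ whose error term depends on $M'$ only through its degree and its first Laplace eigenvalue. In particular, on every family of expander covers there is a uniform power saving, and the Ruelle zeta functions have a common strip free of zeros and poles, apart from the pole at the entropy. In constant curvature this is a consequence of the trace formula.

More generally, we give a region of parabolic shape in which all $L$-functions of $M$, for all unitary representations of $\pi_1(M)$, are holomorphic and non-zero. Applications include an effective Chebotarev theorem and an analogue of Selberg's $\frac3{16}$-theorem for every negatively curved metric on an arithmetic manifold.
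\end{abstract}
\maketitle

\section{Introduction}

\subsection{Closed geodesics and expanders}
Let $M$ be a closed, connected, smooth Riemannian manifold of negative sectional curvature, and let $h$ be the topological entropy of its geodesic flow. We write $\pi_M(T)$ for the number of oriented primitive closed geodesics $\gamma$ of length $\ell(\gamma)\leqslant T$. Margulis \cite{Mar} proved that $\pi_M(T)\sim e^{hT}/hT$. The error in this formula is governed by the Ruelle zeta function
$$
\zeta_M(s)=\prod_\gamma\big(1-e^{-s\ell(\gamma)}\big)^{-1},\qquad \Re s>h .
$$
A connected finite cover $M'$ has the same entropy as $M$, so its counting function has the same main term. How large must $T$ be, in terms of $M'$, before this term dominates? For hyperbolic surfaces the Selberg trace formula gives an answer in terms of the first non-zero Laplace eigenvalue $\lambda_1(M')$.

\begin{thmA}
Let $M$ be a closed hyperbolic surface. There is $c>0$ such that every connected cover $M'$ of degree $n$ satisfies
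$$
\pi_{M'}(T)=\li(e^{T})+O_M\big(n\,e^{(1-c\lambda_1(M'))T}\big).
$$
\end{thmA}

By Brooks \cite{Bro} and Burger \cite{Bur}, $\lambda_1$ is bounded below along a family of covers exactly when the associated Schreier graphs are expanders. On such a family the main term dominates as soon as $T$ exceeds a fixed multiple of $\log n$.

In variable curvature there is no exact formula of this kind, and error terms come from Dolgopyat's method \cite{Dol}. For a \emph{single} manifold, a power saving was obtained by Pollicott--Sharp \cite{PS} for surfaces, by Giulietti--Liverani--Pollicott \cite{GLP} under a pinching condition, and by Stoyanov \cite{Sto} under a regularity condition on the Gibbs measure. Very recently Wu \cite{Wu} obtained it for all smooth contact Anosov flows. These theorems apply to each cover separately, with an exponent that depends on the cover.

Estimates that are \emph{uniform} in the cover have been developed for convex cocompact manifolds of constant curvature. Congruence covers were treated by Bourgain--Gamburd--Sarnak \cite{BGS}, Oh--Winter \cite{OW}, Magee--Oh--Winter \cite{MOW} and Sarkar \cite{Sar}. For Schottky surfaces, Magee--Naud \cite{MN} handled high frequencies for all unitary twists, and Soares \cite{Soa} handled all two-sided expanders. In variable curvature, Moy \cite{Moy} proved that random covers of a closed surface have a gap for Pollicott--Ruelle resonances in any fixed bounded range of frequencies. Uniformity at high frequency is left as a conjecture there.

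In this paper we prove the analogue of Theorem A for every closed negatively curved manifold.

\subsection{Statement of results}
The manifold $M$ is fixed throughout, and $\Gamma=\pi_1(M)$.

\begin{theorem}[Main Theorem]\label{thm:main}
There are $c,C>0$, depending only on $M$, with the following property. Let $M'$ be a connected cover of $M$ of degree $n$, and put $\lambda_1=\lambda_1(M')$. Then $\zeta_{M'}/\zeta_M$ is holomorphic and non-zero in the half-plane $\Re s>h-c\lambda_1$, and for all $T\geqslant1$,
$$
\big|\pi_{M'}(T)-\li(e^{hT})\big|\leqslant \frac{Cn}{\lambda_1}\,e^{(h-c\lambda_1)T}.
$$
\end{theorem}

\begin{remark}
The linear dependence on $\lambda_1$ in the exponent cannot be improved. If $M'$ is a hyperbolic surface with $\lambda_1<\frac14$, then $\zeta_{M'}$ has a pole at the larger root of $s(1-s)=\lambda_1$.
\end{remark}

Theorem \ref{thm:main} follows from a result on $L$-functions. Let $F$ be a real H\"older function on the unit tangent bundle $SM$, let $P$ be its pressure, and write $F(\gamma)$ for its integral over $\gamma$. For a finite-dimensional unitary representation $(\rho,V)$ of $\Gamma$, put
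$$
L_F(s,\rho)=\prod_\gamma\det\big(1-\rho(\gamma)e^{F(\gamma)-s\ell(\gamma)}\big)^{-1},\qquad \Re s>P .
$$
These functions were studied for fixed $\rho$ by Adachi--Sunada and Parry--Pollicott, see \cite{AS,PP}. Fix a finite generating set $S$ of $\Gamma$ and define
$$
\kappa(\rho)=\min_{\|v\|=1}\ \max_{g\in S}\|\rho(g)v-v\|^2,\qquad
\Delta(t,\rho)=\min\{1,\ \kappa(\rho)+t^2\}.
$$

\begin{theorem}[Universal zero-free region]\label{thm:region}
There are $c,C>0$, depending only on $M$, $F$ and $S$, such that for every $\rho$ the function $L_F(s,\rho)$ extends holomorphically and without zeros to
$$
\{\,s:\ \Re s>P-c\,\Delta(t,\rho)\,\},\qquad t=\operatorname{Im}s .
$$
In this region, $|L_F'/L_F(s,\rho)|\leqslant C\dim\rho\cdot(2+|t|)^{C}/\Delta(t,\rho)$.
\end{theorem}

In particular, no finite cover of $M$, expanding or not, has a zero or pole of its zeta function in $\Re s>h-c\min\{1,t^2\}$. We also obtain a Chebotarev theorem that is uniform in the cover, and with it a bound of Linnik type.

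\begin{cor}[Effective Chebotarev theorem]\label{cor:cheb}
Let $M'\to M$ be a connected finite Galois cover with group $G$, let $\mathcal C\subset G$ be a conjugacy class, and put $\lambda_1=\lambda_1(M')$. The number of primitive closed geodesics on $M$ of length at most $T\geqslant 1$ whose class in $G$ is $\mathcal C$ equals
$$
\frac{|\mathcal C|}{|G|}\li(e^{hT})+O_M\Big(\frac{|\mathcal C|}{\lambda_1}\,e^{(h-c\lambda_1)T}\Big).
$$
The shortest of them has length $O_M(\lambda_1^{-1}\log(2|G|))$.
\end{cor}

\begin{remark}
Our constants are not explicit. In particular, we do not prove the conjectures in \cite{Moy}, which predict a specific width for a strip free of Pollicott--Ruelle resonances. Nor do we prove, in variable curvature, that a uniform strip forces $\lambda_1$ to be bounded below.
\end{remark}

\subsection{Congruence covers and random covers}
Changing the metric on $M$ changes $\lambda_1(M')$ by a factor bounded independently of $M'$. Known gaps for locally symmetric metrics can therefore be inserted into Theorem \ref{thm:main}. We use Clozel's theorem \cite{Clo} in case (1) below, Magee--Naud--Puder \cite{MNP} in case (2), and \cite{Bro} in case (3).

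\begin{cor}
For any negatively curved metric on $M$ there is $\eta>0$ such that
$$
\pi_{M'}(T)=\li(e^{hT})+O_M\big(n\,e^{(h-\eta)T}\big)
$$
holds for the following covers $M'$ of degree $n$:
\begin{enumerate}[(1)]
\item all congruence covers, if the underlying manifold is an arithmetic locally symmetric space of rank one;
\item a uniformly random cover, with probability tending to $1$ as $n\to\infty$, if $M$ is an orientable surface;
\item all connected covers, if $\Gamma$ has Property (T).
\end{enumerate}
\end{cor}

\subsection{Outline of the proofs}
We bound $(1-\cL_{s,\rho})^{-1}$, where $\cL_{s,\rho}$ is the twisted transfer operator of a symbolic coding of the geodesic flow.

\subsubsection{High frequencies}
Cut a long orbit segment in the middle. Its class in $\Gamma$ is the product of an element determined by the past and an element determined by the future. Uniformity in $\rho$ therefore follows from a bound for the kernel $e^{it\Phi(\mathrm{past},\mathrm{future})}$ against \emph{arbitrary} bounded functions with values in a Hilbert space. Here $\Phi$ is essentially the Gromov product.

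The function $\Phi$ is only H\"older. However, on most cylinders it agrees with the smooth distance function to an accuracy of $|t|^{-3/2}$. We then run the induction on scales of Dyatlov--Jin \cite{DJ}. Without pinching, the phase need not be comparable to its bilinear part at a given scale. The main new point is that it is comparable at almost all scales, outside an exponentially small set (Lemmas \ref{lem:escape} and \ref{lem:regular}). No doubling property of the measure and no Pesin theory are needed.

\subsubsection{Low frequencies}
If $f$ is almost fixed by the operator with parameters $(t,\rho)$, then a normalized $k$-th tensor power of $f$ is almost fixed by the operator with parameters $(kt,\rho^{\otimes k})$. Taking $k\asymp1/|t|$ brings us to the high-frequency range. This use of tensor powers is due to Soares \cite{Soa}. We combine it with an a priori bound that avoids a logarithmic loss, and this gives the term $t^2$ in $\Delta$. The same bound shows that $f$ is almost locally constant, which gives the term $\kappa(\rho)$.

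\subsection{Structure of the paper}
In \S\ref{sec:prelim} we collect facts on the distance function and on symbolic dynamics. In \S\ref{sec:trees} we prove an abstract estimate for oscillatory integrals, and in \S\ref{sec:high} we deduce the high-frequency bound. Theorem \ref{thm:region} is proved in \S\ref{sec:region}. Theorem \ref{thm:main} and Corollary \ref{cor:cheb} are proved in \S\ref{sec:count}.

\subsection{Notation}
The letters $c,C$ denote positive constants that may change from line to line. They never depend on $\rho$ or $t$, and neither do the constants implied by $\ll$, $\asymp$ and $O(\cdot)$. We write $\E_{b\in J}$ for the average over $J$. For a function of two variables we put
$$
\Box\Phi=\Phi(a,b)-\Phi(a,b')-\Phi(a',b)+\Phi(a',b').
$$
A function is \emph{split} if it is the sum of a function of $a$ and a function of $b$, that is, if $\Box\Phi=0$.

\section{Preliminaries}\label{sec:prelim}

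\subsection{The distance function}
Let $d$ be the distance on the universal cover $\wt M$, and let $H(x,y)=\nabla_x\nabla_y d(x,y)$ be its mixed derivative. Fix $o\in\wt M$. For distinct points $\xi,\eta$ at infinity, let $B_\xi$ be the Busemann function vanishing at $o$. Let $\mathcal G(\xi,\eta)$ be the constant value of $B_\xi+B_\eta$ on the geodesic from $\xi$ to $\eta$. We use three standard facts.

\begin{enumerate}[(D1)]
\item On $\{d\geqslant1\}$, each covariant derivative of $d$ of positive order is bounded. Horospheres are smooth, with uniform bounds of every order.

Indeed, large spheres and horospheres are uniformly smooth by the graph transform \cite{HPS}. This bounds the derivatives of $d$ in each variable separately. Elliptic regularity then bounds the mixed derivatives.

\item $H(x,y)$ vanishes on vectors tangent to the geodesic $xy$. On $\{d\geqslant 1\}$ we have $e^{-Cd}\ll\|H\|\ll e^{-cd}$, and $\log\|H(x,y)\|$ is Lipschitz as $x$ and $y$ slide along a fixed geodesic.

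Indeed, on normal vectors $-H$ is the inverse of the Jacobi tensor that vanishes at $x$. The claims follow from Rauch's theorem and the symmetry in $x$ and $y$.

\item If the broken geodesic $\xi\to X\to Y\to\eta$ turns by angles $\alpha_X,\alpha_Y\leqslant\frac12$, then
$$
\mathcal G(\xi,\eta)=B_\xi(X)+d(X,Y)+B_\eta(Y)+O(\alpha_X^2+\alpha_Y^2).
$$
Indeed, by comparison with constant curvature, a hinge that turns by $\alpha\leqslant1$ is longer than the opposite side by $O(\alpha^2)$. The other two angles of that triangle are at most $\alpha$. Apply this twice.
\end{enumerate}

\subsection{Symbolic dynamics}
We refer to \cite{Bow,PP} for this subsection. Choose a Markov family of small proper rectangles $R_i$ for the geodesic flow. It gives a mixing subshift of finite type $(\Sigma,\sigma)$ and a positive H\"older return time $\bar\tau$. The suspension maps onto $SM$. This map is bounded-to-one, and it is one-to-one over the orbits that avoid the boundaries of the rectangles.

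Fix lifts $\wt R_i\subset S\wt M$. For each allowed transition $i\to j$ there is $g(i,j)\in\Gamma$ such that the corresponding orbit segments lead from $\wt R_i$ to $g(i,j)\wt R_j$. We put
$$
g(\omega)=g(\omega_0,\omega_1),\qquad g_n(\omega)=g(\omega)g(\sigma\omega)\cdots g(\sigma^{n-1}\omega).
$$
If $\sigma^n\omega=\omega$, then $g_n(\omega)$ represents the class of the corresponding closed geodesic.

Each $\omega\in\Sigma$ codes an orbit in $S\wt M$ that crosses $\wt R_{\omega_0}$ at step $0$. Let $v_j(\omega)$ be its $j$-th crossing and $x_j(\omega)\in\wt M$ the base point of $v_j(\omega)$. We write $\omega=(a,b)$, with past $a=(\omega_j)_{j\leqslant0}$ and future $b=(\omega_j)_{j\geqslant0}$. The endpoints of the geodesic are then of the form $\xi(a)$ and $\eta(b)$. There is $\theta\in(0,1)$ such that the following hold.

\begin{enumerate}[(S1)]
\item If $\omega,\omega'$ agree on an interval containing $0$ and $[j-m,j+m]$, then $v_j(\omega)$ and $v_j(\omega')$ are $O(\theta^m)$ apart.
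\item Fix $\omega_i$ for $i\leqslant j$, where $j\geqslant0$. As the other coordinates vary, $v_j(\omega)$ fills an unstable slice of a lifted rectangle. The projection of this slice along the flow to a nearby strong unstable leaf contains a ball of radius $c$. The same holds with time reversed.
\end{enumerate}

\begin{lemma}\label{lem:connected}
Consider the undirected graph with vertices $(i,g)$, $g\in\Gamma$, in which $(i,g)$ is joined to $(j,g\,g(i,j))$ for every allowed transition $i\to j$. This graph is connected.
\end{lemma}

\begin{proof}
Take a component, with stabilizer $\Gamma_0\subset\Gamma$. Let $Y\subset S\wt M$ be the union of the orbits coded by paths in this component. Then $Y$ is closed and flow-invariant, it has non-empty interior, and $\Gamma_0\backslash Y$ is compact.

The indicator function of $\Gamma_0\backslash Y$ is thus an invariant $L^2$-function for the Liouville measure of the connected manifold $\Gamma_0\backslash S\wt M$. Hopf's argument applies to such functions also in infinite measure \cite{Cou}, and shows that it is almost everywhere constant. Hence $Y=S\wt M$. Uniquely coded orbits are dense, so there is no other component.
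\end{proof}

\subsection{Transfer operators}
Let $\Sigma^+$ be the one-sided shift. By Sinai's lemma and the Ruelle--Perron--Frobenius theorem, there are H\"older functions $\tau$ and $p>0$ on $\Sigma^+$ with the following properties. The function $\tau$ is cohomologous to $\bar\tau$. The function $\log p$ is cohomologous to the integral of $F-P$ over one return. Finally, $\sum_{\sigma y=x}p(y)=1$.

Let $\mu$ be the corresponding Gibbs measure, on $\Sigma$ or on $\Sigma^+$. Writing $\tau_n$ for Birkhoff sums and $p_n$ for Birkhoff products, we have $p_n(y)\asymp\mu[y_0\cdots y_{n-1}]$.

For $f\colon\Sigma^+\to V$, let $[f]$ be the least constant such that $\|f(x)-f(x')\|\leqslant[f]\theta^j$ whenever $x,x'$ share their first $j\geqslant1$ symbols. Increasing $\theta$, we may assume that $[\tau]$ and $[\log p]$ are finite. We use the norms
$$
\|f\|_\theta=\|f\|_\infty+[f],\qquad\|f\|_{(t)}=\|f\|_\infty+[f]/|t| .
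$$
The normalized transfer operator is
$$
\cL_{s,\rho}f(x)=\sum_{\sigma y=x}p(y)\,e^{-(s-P)\tau(y)}\rho(g(y))^{-1}f(y).
$$
For $s=P+it$ it is a contraction of $L^\infty$ and of $L^2(\mu)$, and it satisfies the Lasota--Yorke inequality
\begin{equation}\label{eq:LY}
[\cL_{s,\rho}^nf]\leqslant C(1+|t|)\|f\|_\infty+\theta^n[f].
\end{equation}
The constant does not depend on $\rho$, because $\rho$ is unitary and $g(y)$ depends on two symbols only.

\section{Oscillatory integrals on smooth trees}\label{sec:trees}

\subsection{Smooth trees}
Let $\mathbb B$ be a Euclidean unit ball, or a product of two such balls. A \emph{smooth tree} is a probability space with a nested sequence of finite partitions into \emph{cells}, starting from the trivial partition at level $0$. Each cell $J$ comes with a map $y_J\colon J\to\frac12\mathbb B$. Each child $J'\subset J$ comes with a smooth embedding $\iota\colon\mathbb B\to\mathbb B$ such that $y_J=\iota\circ y_{J'}$ on $J'$. We require:
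\begin{enumerate}[(T1)]
\item every child $J'$ of $J$ has measure at least $c$ times that of $J$;
\item $y_J(J)$ contains a ball of radius $c$;
\item $c|v|\leqslant|D\iota\,v|\leqslant\frac12|v|$, and $\|\iota\|_{C^k}\leqslant C_k$ for all $k$.
\end{enumerate}
In this section constants may depend on those in (T1)--(T3). The subtree below a cell is a smooth tree, and so is the product of two smooth trees.

Write $\|G\|_k$ for the maximum over $\mathbb B$ of the norms of the derivatives of $G$ of order at most $k$. If $J'$ lies $L$ levels below $J$, the chain rule and induction on $L$ show that the composite map $\iota$ satisfies
\begin{equation}\label{eq:contract}
\|D\iota\|_k\leqslant C_k2^{-L}.
\end{equation}
A function $G$ on $\mathbb B$, viewed in the chart of $J$, pulls back to $G_{J'}=G\circ\iota$.

\subsection{Escaping the zeros of a smooth function}
The next lemma says that on most small cells, a smooth function is either almost constant or extremely small.

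\begin{lemma}[Escape lemma]\label{lem:escape}
For every $A\geqslant1$ there are $k\geqslant1$, $c>0$ and $p_*$ with the following property. Let $J$ be a cell, let $G$ be a $C^k$ function on $\mathbb B$ with values in a Banach space, and let $p\geqslant p_*$. Call a cell $J'$ lying $p$ levels below $J$ \emph{exceptional} unless
\begin{equation}\label{eq:escape}
\|G_{J'}-G_{J'}(z)\|_k\leqslant\tfrac12\|G_{J'}(z)\|+e^{-Ap}\|G\|_k\qquad\text{for all }z\in\mathbb B .
\end{equation}
Then the exceptional cells have total relative measure at most $e^{-cp}$ in $J$.
\end{lemma}

\begin{proof}
Choose $k$ with $2^{-k}\leqslant e^{-5A}$. Let $J'$ lie $L$ levels below $J$, and let $m(J')$ be the supremum of $\|G\|$ on $y_J(J')$. By (T2) and (T3), $y_J(J')$ contains a ball whose radius is bounded below in terms of $L$. Let $Q$ be the Taylor polynomial of $G$ of degree $k-1$ at the centre of this ball.

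On $\iota(\mathbb B)$ the $j$-th derivative of $G-Q$ is $O(2^{-(k-j)L}\|G\|_k)$ for $j\leqslant k$. So \eqref{eq:contract} gives
$$
\|(G-Q)\circ\iota\|_k\leqslant C_k2^{-kL}\|G\|_k .
$$
By the Landau--Kolmogorov inequality on the ball, the coefficients of $Q$ are at most $\varepsilon\|G\|_k+C_{\varepsilon,L}\,m(J')$, for any $\varepsilon>0$. We can therefore fix $L$ and $C_0$ such that
\begin{equation}\label{eq:step}
\|G_{J'}\|_k\leqslant\tfrac12e^{-4AL}\|G\|_k+C_0\,m(J').
\end{equation}
We take $L$ so large that pulling back by $L$ or more levels does not increase $\|\cdot\|_k$. Inequality \eqref{eq:step} holds equally with any descendant of $J$ in place of $J$.

Call $J'$ \emph{large} if $\|G_{J'}\|_k\leqslant2C_0m(J')$. If $J'$ is not large, then by \eqref{eq:step} the norm has dropped by a factor $e^{-4AL}$ over the last $L$ levels.

Call $J'$ \emph{settled} if $\|G_{J'}-v\|_k\leqslant\|v\|/10$ for some vector $v$. This implies \eqref{eq:escape}, and it passes to all descendants at depth $L$ or more. Every large cell has a settled descendant at a fixed depth $L'$, a multiple of $L$. To find it, pick a point of the cell where $\|G\|\geqslant m(J')/2$, let $v$ be the value there, and apply \eqref{eq:contract}.

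Now follow a random branch below $J$, and inspect the depths $L,2L,\dots,NL$, where $N=\lfloor(p-L-L')/L\rfloor$. For large $p$ we have $NL\geqslant3p/4$. If at least half of the inspected cells are not large, then the norm at depth $p$ is at most $e^{-3Ap/2}\|G\|_k$, and \eqref{eq:escape} holds. Otherwise the branch meets at least $NL/2L'$ large cells whose levels are at least $L'$ apart. By (T1), each of them is followed by a settled cell with conditional probability bounded below. The probability that all these trials fail is at most $e^{-cp}$.
\end{proof}

\subsection{Statement of the estimate}
Consider two smooth trees modelled on a ball. We denote their points by $a$ and $b$, their cells by $I$ and $J$, and their root charts by $x$ and $y$.

\begin{prop}[Oscillatory integral estimate]\label{prop:osc}
For every $K\geqslant1$ there are $k$, $c>0$ and $n_0$ with the following property. Let $n\geqslant n_0$, and let $E$ be a smooth real function on the closure of $\mathbb B\times\mathbb B$ such that
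$$
\|\partial_x\partial_yE\|\geqslant e^n\ \text{ everywhere},\qquad\|\partial_x\partial_yE\|_{2k}\leqslant e^{Kn}.
$$
Then every function $f$ with values in the unit ball of a Hilbert space satisfies
$$
\E_a\big\|\E_b\,e^{iE(x(a),y(b))}f(b)\big\|^2\leqslant e^{-cn}.
$$
\end{prop}

The proof occupies the rest of this section. Let $E_{I,J}$ be the pullback of $E$ to the charts of $I$ and $J$, and put
$$
H_{I,J}=\partial_x\partial_yE_{I,J},\qquad\Omega(I,J)=\sup\|H_{I,J}\| .
$$
Given $(a,b)$, let $I=I_i(a)$ and $J=J_j(b)$ be the cells of levels $i$ and $j$ that contain $a$ and $b$. We set
$$
u(i,j)=\|H_{I,J}(x_I(a),y_J(b))\|,\qquad N(i,j)=\max_{\alpha,\beta\leqslant k}\ \sup\|D_x^\alpha D_y^\beta H_{I,J}\| .
$$
By (T3) there is $\Lambda\geqslant1$ such that passing to a child, in either variable, multiplies $u$ by a number in $[e^{-\Lambda},\frac12]$. It also multiplies $\Omega$ by at most $\frac12$. Moreover $N(i,j)\ll e^{Kn}$.

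We fix the parameters in the following order. Put $A=40\Lambda(K+1)$, and take $k$ from Lemma \ref{lem:escape}. Next choose a large integer $p_0$, and put $R=e^{Ap_0}$. Finally, $n$ is large. Implied constants do not depend on $p_0$.

\subsection{Almost all scales are regular}
Let $\mathcal I$ be the set of integers in $[n/4\Lambda,\,n/2\Lambda]$. For $i\in\mathcal I$, let $j(i)$ be the least $j$ with $u(i,j)\leqslant1/R$. It depends on $(a,b)$. The bounds on $u$ show that
$$
n/2\Lambda\leqslant j(i)\ll n,\qquad e^{-\Lambda}/R\leqslant u(i,j(i))\leqslant1/R .
$$
They also show that $j(\cdot)$ is non-increasing and takes each value $O(1)$ times. We call $i$ \emph{regular} if $N(i,j(i))\leqslant R\,u(i,j(i))$.

\begin{lemma}\label{lem:regular}
If $p_0$ is large, then outside a set of pairs $(a,b)$ of measure $e^{-c(p_0)n}$, at most $n/p_0^2$ elements of $\mathcal I$ fail to be regular.
\end{lemma}

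\begin{proof}
For integers $i,j\geqslant0$ and $p\geqslant p_0$, put $I=I_i(a)$ and $J=J_j(b)$. Let $\iota$ be the map from the chart of $J_{j+p}(b)$ to that of $J$. We define two events.
\begin{itemize}
\item $\mathcal A^+(i,j,p)$: the cell $J_{j+p}(b)$ is exceptional for $y\mapsto H_{I,J}(x_I(a),y)$.
\item $\mathcal A^-(i,j,p)$: the cell $I_{i+p}(a)$ is exceptional for the $C^k(\mathbb B)$-valued function $x\mapsto H_{I,J}(x,\iota(\cdot))$.
\end{itemize}
For fixed $a$, the first event is determined by $J_{j+p}(b)$, and it has probability at most $e^{-cp}$ given $J_j(b)$. The same holds for the second event with the roles of $a$ and $b$ exchanged.

Suppose that $N(i,j)\leqslant e^{Ap}u(i,j)$ and that neither event occurs. Inequality \eqref{eq:escape} for the first function gives $\|H_{I,J}(x_I(a),\iota(\cdot))\|_k\leqslant3u(i,j)$. Inequality \eqref{eq:escape} for the second function then shows that all the relevant derivatives of $H_{I,J}$, pulled back in both variables, are $O(u(i,j))$. Hence
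$$
N(i+p,j+p)\leqslant Cu(i,j)\leqslant Ce^{2\Lambda p}u(i+p,j+p)\leqslant e^{Ap/2}u(i+p,j+p).
$$

Let $p_1\in(n/40\Lambda,\,n/20\Lambda]$ be of the form $2^\nu p_0$, and let $i\in\mathcal I$. We apply the above for $p=p_1,p_1/2,\dots,p_0$ in turn, at the positions
$$
(i-2p+p_0,\ j(i)-2p+p_0).
$$
The hypothesis holds at the first position, since $Ap_1\geqslant(K+1)n$ and $u\geqslant e^{-\Lambda}/R$ there. The last step ends at $(i,j(i))$. Thus, if $i$ is not regular, then $\mathcal A^+$ or $\mathcal A^-$ occurs at one of these positions. To such an event we attach the interval $[i-2p+p_0,\,i]$ if it is of type $\mathcal A^-$, and the interval $[j(i)-2p+p_0,\,j(i)]$ if it is of type $\mathcal A^+$.

Suppose that more than $n/p_0^2$ indices are not regular. At least half of them give events of the same type. By Vitali's covering lemma we can select $q$ of these events whose intervals are disjoint and whose parameters $p$ have sum $w\gg n/p_0^2$. Note that $q\leqslant w/p_0$ and $w\ll n$.

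For a prescribed list of such events, condition on the variable belonging to the other tree. Since the intervals are disjoint, all the events occur with probability at most $e^{-cw}$. Since $j(\cdot)$ is monotone, the list is determined by its type, a set of $q$ values of $i$, a multiset of $q$ values of $j$, and a composition of $w$ into $q$ parts. For given $q$ and $w$ the number of lists is therefore at most
$$
(Cn/q)^{3q}\leqslant(Cp_0^3)^{3w/p_0}\leqslant e^{cw/2}
$$
when $p_0$ is large. Summing over $q$ and $w$ proves the lemma.
\end{proof}

\subsection{Cancellation at a regular scale}
For a cell $I$, let $\mathcal J(I)$ be the partition of the second tree into the maximal cells $J$ with $\Omega(I,J)\leqslant1$.

\begin{lemma}\label{lem:good}
There is $C_1$, independent of $p_0$, such that the following holds with $\varepsilon=R^{-C_1}$. Let $i$ be regular for $(a,b)$, let $I=I_i(a)$, and let $J\in\mathcal J(I)$ contain $b$. Then the operator $L^2(J)\to L^2(I)$ with kernel $e^{iE}$, taken with respect to the normalized measures, has norm at most $1-\varepsilon$.
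\end{lemma}

\begin{proof}
Put $J^*=J_{j(i)}(b)$ and $u=u(i,j(i))\asymp1/R$. By regularity, $H_{I,J^*}$ and its first derivatives are bounded by $1$. In particular $J^*\subset J$. Going up one level at least doubles $u$, and $\Omega(I,J)\leqslant1$, so $J^*$ lies $O(\log R)$ levels below $J$.

Work in the charts of $I$ and $J^*$. Within distance $cu$ of the point corresponding to $(a,b)$, the matrix $H_{I,J^*}$ varies by at most $u/10$. The cells containing $a$ and $b$ at a suitable depth $O(\log R)$ lie within this distance. By (T2) their images contain balls of radius $r=R^{-O(1)}$. Choose $x,x'$ in the first ball and $y,y'$ in the second, with $x-x'$ and $y-y'$ of length $r$ and directed along the top singular vectors of the matrix. Then $|\Box E_{I,J^*}|\geqslant\frac9{10}ur^2$ at these four points.

The bound $|\Box E|\geqslant\frac12ur^2$ persists when the four points move within cells of depth $O(\log R)$. By (T1), we get $|\Box E|\geqslant R^{-O(1)}$ on a subset of $I^2\times J^2$ of relative measure $R^{-O(1)}$. On all of $I^2\times J^2$ we have $|\Box E|\leqslant\Omega(I,J)\leqslant1$. The fourth power of the operator norm is at most $\E\cos(\Box E)$, and this is at most $1-R^{-O(1)}$.
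\end{proof}

We call a pair $(I,J)$ with $J\in\mathcal J(I)$ \emph{good} if it satisfies the conclusion of Lemma \ref{lem:good}. The same norm bound then holds for functions with values in a Hilbert space.

\subsection{Finishing the proof of Proposition \ref{prop:osc}}
The following induction adapts that of \cite{DJ}. Choose $L=O(p_0)$ with $\delta=2^{-L}\leqslant\varepsilon/100$. For $x\in\mathbb B$ put
$$
f_{I,J}(x)=\E_{b\in J}\exp\big(iE_{I,J}(x,y_J(b))-iE_{I,J}(x,0)\big)f(b),
$$
and define
$$
\|f_{I,J}\|_*=\max\big\{\sup\|f_{I,J}\|,\ (4\delta)^{-1}\sup\|Df_{I,J}\|\big\}.
$$

We use only cells $I$ whose level is a multiple of $L$. Let $\mathcal J^-(I)$ be the partition $\mathcal J(\cdot)$ belonging to the ancestor of $I$ that lies $L$ levels higher. Its cells satisfy $\Omega(I,\cdot)\leqslant\delta$, so it refines $\mathcal J(I)$. For the root, let $\mathcal J^-(I)$ be any partition into cells with $\Omega(I,\cdot)\leqslant\delta$. For these cells $\|f_{I,J}\|_*\leqslant1$.

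Let $J\in\mathcal J(I)$. Let $J_\alpha$ be the cells of $\mathcal J^-(I)$ inside $J$, with relative measures $q_\alpha$ and chart maps $\iota_\alpha$. Put
$$
W^2=\sum_\alpha q_\alpha\|f_{I,J_\alpha}\|_*^2 .
$$
We have
\begin{equation}\label{eq:merge}
f_{I,J}=\sum_\alpha q_\alpha e^{i\psi_\alpha}f_{I,J_\alpha},\qquad\psi_\alpha(x)=E_{I,J}(x,\iota_\alpha(0))-E_{I,J}(x,0),
\end{equation}
and $\|D\psi_\alpha\|\leqslant1$. Hence $\|f_{I,J}\|\leqslant W$ and $\|Df_{I,J}\|\leqslant2W$. If $I'$ lies $L$ levels below $I$, then $f_{I',J}$ is the pullback of $f_{I,J}$, so $\|Df_{I',J}\|\leqslant2\delta W$. Therefore
$$
w(I',J):=\|f_{I',J}\|_*^2/W^2\leqslant\max\big\{\tfrac14,\ \sup\|f_{I',J}\|^2/W^2\big\}\leqslant1 ,
$$
where we put $w=0$ if $W=0$.

Suppose now that $(I,J)$ is good, and let $x=x_I(a)$ with $a\in I$. In \eqref{eq:merge}, replace $f_{I,J_\alpha}(x)$ by $f_{I,J_\alpha}(0)$. For $b\in J_\alpha$ we also have
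$$
E_{I,J}(x,\iota_\alpha(0))=E_{I,J}(x,y_J(b))+(\text{a function of }b)+O(\delta),
$$
with error at most $\delta$, because $\Omega(I,J_\alpha)\leqslant\delta$. Hence there is a function $\tilde f$ on $J$, with $L^2$-norm at most $W$, such that
$$
\|f_{I,J}(x_I(a))\|\leqslant\big\|\E_{b\in J}\,e^{iE(x(a),y(b))}\tilde f(b)\big\|+3\delta W .
$$
For $a\in I'$, the left side differs from $\sup\|f_{I',J}\|$ by at most $3\delta W$. So the quadratic mean of $\sup\|f_{I',J}\|$ over the cells $I'\subset I$ is at most $(1-\varepsilon/2)W$. Since $\max\{\frac14,z\}\leqslant\frac14(1+3z)$ for $0\leqslant z\leqslant1$, we obtain
\begin{equation}\label{eq:gain}
\E_{I'\subset I}\,w(I',J)\leqslant1-\varepsilon/4\qquad\text{if $(I,J)$ is good.}
\end{equation}

For $0\leqslant m\leqslant n/2\Lambda L$, let $J^m\in\mathcal J(I_{mL}(a))$ be the cell containing $b$. Put $w_m(a,b)=w(I_{(m+1)L}(a),J^m)$. Unrolling the definition of $w$, and using the Cauchy--Schwarz inequality at the last step, we get
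$$
\big\|\E_b\,e^{iE(x(a),y(b))}f(b)\big\|^2\leqslant\E_b\prod_mw_m(a,b).
$$
Let $\nu(a,b)$ be the number of $m$ for which $(I_{mL}(a),J^m)$ is good. For fixed $b$, successive conditioning and \eqref{eq:gain} give
$$
\E_a\Big[(1-\varepsilon/4)^{-\nu}\prod_mw_m\Big]\leqslant1 .
$$
Since $L=O(p_0)$, the set $\mathcal I$ contains at least $2n/p_0^2$ multiples of $L$ when $p_0$ is large. By Lemmas \ref{lem:regular} and \ref{lem:good}, we have $\nu\geqslant n/p_0^2$ outside a set of measure $e^{-c(p_0)n}$. Therefore
$$
\E_{a,b}\prod_mw_m\leqslant e^{-c(p_0)n}+(1-\varepsilon/4)^{n/p_0^2}.
$$
The parameter $p_0$ is fixed, so the proposition follows. \qed

\section{High-frequency estimate}\label{sec:high}

\subsection{The phase function}
For each symbol fix a future $b_*$ that starts with it. For $\omega=(a,b)$, take $b_*$ with the same initial symbol as $b$, and put
$$
\Phi(a,b)=\sum_{j\geqslant1}\big(\tau(\sigma^{-j}(a,b))-\tau(\sigma^{-j}(a,b_*))\big).
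$$

\begin{lemma}\label{lem:phase}
For a fixed value of $\omega_0$, the function $\Phi(a,b)-\mathcal G(\xi(a),\eta(b))$ is split.
\end{lemma}

\begin{proof}
We have
$$
\sum_{j=-n}^{n-1}\bar\tau(\sigma^j\omega)=d(x_{-n},x_n)=\mathcal G(\xi,\eta)-B_\xi(x_{-n})-B_\eta(x_n).
$$
Apply $\Box$ and let $n\to\infty$. On the left we may replace $\bar\tau$ by $\tau$, since the coboundary terms contribute $o(1)$. The terms with $j\geqslant0$ then depend only on $b$, so the limit is $\Box\Phi$. On the right, the Busemann terms contribute $o(1)$ by (S1).
\end{proof}

\subsection{The trees attached to a cylinder}\label{sec:geomtrees}
A \emph{cylinder of radius $m$} is a set $Z=Z^-\times Z^+$ obtained by prescribing $\omega_j$ for $|j|\leqslant m$. We give $Z^-$ and $Z^+$ the normalized restrictions of the laws of the past and of the future. By the Gibbs property, their product is comparable to $\mu/\mu(Z)$ on $Z$.

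Choose a reference point $(a^0,b^0)\in Z$ and a large constant $L_0$. The cells of level $j$ in $Z^+$ are obtained by prescribing the symbols up to index $l=m+jL_0$. For such a cell $J$ pick $b_J\in J$, with $b_J=b^0$ for the root. Consider the horosphere centred at $\xi(a^0)$ that passes through $x_l(a^0,b_J)$. Its exponential map at this point, rescaled by a fixed small factor, is a chart on $\mathbb B$. We let $y_J(b)$ be the point, in this chart, where the geodesic from $\xi(a^0)$ to $\eta(b)$ crosses the horosphere. The maps $\iota$ are given by sliding along geodesics towards $\xi(a^0)$.

If the rectangles are small and $L_0$ is large, this is a smooth tree with constants independent of all choices. Indeed, (T1) is the Gibbs property, (T2) is (S2), and (T3) follows from (D1) and hyperbolicity. Reversing time gives a smooth tree on $Z^-$. We denote by $X(a),Y(b)\in\wt M$ the crossing points with the two root horospheres.

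\subsection{Cancellation on most cylinders}

\begin{prop}\label{prop:cancel}
For all large $|t|$ there is a family $\mathcal Z$ of disjoint cylinders, with radii between $c\log|t|$ and $C\log|t|$ and of total measure at least $1-|t|^{-c}$, with the following property. For every $Z\in\mathcal Z$, and all functions $f^\pm$ on $Z^\pm$ with values in the unit ball of a Hilbert space,
\begin{equation}\label{eq:cancel}
\big|\E_{a\in Z^-}\E_{b\in Z^+}\,e^{-it\Phi(a,b)}\langle f^-(a),f^+(b)\rangle\big|\leqslant|t|^{-c}.
\end{equation}
\end{prop}

\begin{proof}
Two cylinders are either nested or disjoint. It is therefore enough to show that every $\omega$ outside a set of measure $|t|^{-c}$ lies in a cylinder of admissible radius satisfying \eqref{eq:cancel}. We can then keep the maximal ones.

By (D2), for every $\omega$ there is $m\in[c_1\log|t|,\,c_2\log|t|]$ with
\begin{equation}\label{eq:choicem}
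\|H(x_{-m}(\omega),x_m(\omega))\|\asymp|t|^{-3/4}.
\end{equation}
Let $\beta>0$ be a small constant, and put $p=\lceil\beta\log|t|\rceil$.

\emph{Step 1: the size of $H$ is stable near most orbits.}
For each $m$ in the above range and each cylinder of radius $m$, fix a reference point and form the two trees of \S\ref{sec:geomtrees}. Let $G$ be the mixed derivative of $d$ in their root charts. By (D1) we have $\|G\|_k\leqslant C_k$ for all $k$. Apply Lemma \ref{lem:escape} to $G$ on the product tree, with $A=2/\beta$, and discard the exceptional cells of level $p$. The total measure discarded is $O(e^{-cp}\log|t|)$.

Let $\omega=(a,b)$ be a remaining point, and let $m$ satisfy \eqref{eq:choicem}. Write $x_{\pm m}=x_{\pm m}(\omega)$. By (T3), the chart of the level $p$ cell of $\omega$ covers a ball $\mathcal B$ of radius $e^{-C_2p}$ about the point $(X(a),Y(b))$. Here $C_2$ does not depend on $\beta$. By \eqref{eq:escape},
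\begin{equation}\label{eq:stable}
\|G(z')-G(z)\|\leqslant\tfrac12\|G(z)\|+O(|t|^{-2})\qquad(z,z'\in\mathcal B).
\end{equation}
Put $r=e^{-2C_2p}$, and take $\beta$ so small that $\theta^m\leqslant r$. Let $x',y'\in\wt M$ be within distance $r$ of $x_{-m}$ and $x_m$ respectively. By (S1), the geodesic through $x'$ and $y'$ crosses the two root horospheres almost orthogonally, at points within $O(r)$ of $X(a)$ and $Y(b)$. These crossing points define some $z'\in\mathcal B$, and (D2) gives $\|H(x',y')\|\asymp\|G(z')\|$. Comparing with the case $(x',y')=(x_{-m},x_m)$, we deduce from \eqref{eq:choicem} and \eqref{eq:stable} that
\begin{equation}\label{eq:Hball}
\|H(x',y')\|\asymp|t|^{-3/4}\qquad\text{for all such }x',y'.
\end{equation}

\emph{Step 2: the phase is smooth up to a negligible error.}
Form the trees of the same cylinder again, now with $\omega$ itself as the reference point, and denote its endpoints by $\xi^0,\eta^0$. Choose $p'=O(p)$ so that the charts of the level $p'$ cells of $\omega$ are mapped into the balls of radius $r/4$ about $x_{-m}$ and $x_m$. The product of these two cells is a cylinder $Z\ni\omega$ of radius $m+L_0p'$.

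Let $(a',b')\in Z$, and put $X=X(a')$ and $Y=Y(b')$. The point $X$ lies on the geodesic from $\xi(a')$ to $\eta^0$. So the broken geodesic $\xi(a')\to X\to Y\to\eta(b')$ turns at $X$ by the angle $\alpha_X$ between the directions to $\eta^0$ and to $Y$. Let $Y^*$ be the point on the ray from $X$ to $\eta^0$ at distance $d(x_{-m},x_m)$ from $X$. Asymptotic rays do not diverge, so $d(Y^*,x_m)\leqslant r/4$. Integrating \eqref{eq:Hball} from $Y^*$ to $Y$ gives
$$
\alpha_X\ll\|\nabla_xd(X,Y)-\nabla_xd(X,Y^*)\|\ll|t|^{-3/4}.
$$
The same bound holds for $\alpha_Y$. By (D3) and Lemma \ref{lem:phase}, on $Z$ we have
$$
t\,\Phi(a',b')=t\,d(X(a'),Y(b'))+(\text{a split function})+O(|t|^{-1/2}).
$$

\emph{Step 3: conclusion.}
The split function can be absorbed into $f^\pm$. Consider $E=-t\,d(X,Y)$ in the charts of the subtrees rooted at $Z^-$ and $Z^+$. By \eqref{eq:Hball} and (T3), its mixed derivative has norm $\gg|t|^{1/4}e^{-Cp'}$ everywhere. This exceeds $|t|^{1/5}$ if $\beta$ is small. By (D1), the $C^{2k}$-norm of the mixed derivative is $O(|t|)$. Proposition \ref{prop:osc}, with $n=\frac15\log|t|$ and $K=6$, now gives \eqref{eq:cancel}.
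\end{proof}

\subsection{The norm estimate}

\begin{prop}[High-frequency estimate]\label{prop:high}
There are $c,C>0$ and $T_0\geqslant2$ with the following property. For $|t|\geqslant T_0$ there is $N\leqslant C\log|t|$ such that, for all $\rho$ and all $s$ with $\operatorname{Im}s=t$ and $|\Re s-P|\leqslant c$,
$$
\|\cL_{s,\rho}^N\|_{(t)}\leqslant\tfrac12,\qquad\|(1-\cL_{s,\rho})^{-1}\|_\theta\leqslant|t|^C .
$$
\end{prop}

\begin{proof}
First let $s=P+it$. Take $n=\lceil C_3\log|t|\rceil$, with $C_3$ so large that $\theta^n\leqslant|t|^{-2}$ and that $n$ exceeds twice the radii in Proposition \ref{prop:cancel}. Let $\|f\|_{(t)}\leqslant1$, let $x\in\Sigma^+$, and let $v\in V$ be a unit vector. Then
$$
\langle\cL_{s,\rho}^{2n}f(x),v\rangle=\sum_yp_{2n}(y)\,e^{-it\tau_{2n}(y)}\langle\rho(g_{2n}(y))^{-1}f(y),v\rangle,
$$
where $y=\omega_{-n}\cdots\omega_{n-1}x$. The words that lie in no cylinder of $\mathcal Z$ contribute $O(|t|^{-c})$.

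Fix $Z\in\mathcal Z$, of radius $q$, and fix $b^0\in Z^+$. For a word in $Z$ write $\mathbf a=\omega_{-n}\cdots\omega_0$ and $\mathbf b=\omega_0\cdots\omega_{n-1}$. Put $y^0=\omega_{-n}\cdots\omega_{-1}b^0$, which depends only on $\mathbf a$. For any past $a$ extending $\mathbf a$ and any future $b$ extending $\mathbf b$, we have
\begin{align*}
p_{2n}(y)&=(1+O(\theta^q))\,p_n(y^0)\,p_n(\mathbf bx),\\
g_{2n}(y)&=g_n(y^0)\,g_n(\mathbf bx),\\
f(y)&=f(y^0)+O(|t|\theta^n),\\
\tau_{2n}(y)&=\Phi(a,b)+\tau_n(\omega_{-n}\cdots\omega_{-1}b_*)+\tau_n(\mathbf bx)+O(\theta^n).
\end{align*}
Up to these errors, the inner product equals $\langle\rho(g_n(y^0))^{-1}f(y^0),\,\rho(g_n(\mathbf bx))v\rangle$. Its first entry depends only on $\mathbf a$, and its second only on $\mathbf b$. By the Gibbs property, the contribution of $Z$ is therefore $O(\mu(Z))$ times an average of the form \eqref{eq:cancel}, plus $O(\mu(Z)|t|^{-c})$. Here we set $f^+=0$ when $\mathbf bx$ is not admissible. Summing over $Z$ gives $\|\cL_{s,\rho}^{2n}f\|_\infty\ll|t|^{-c}$. By \eqref{eq:LY},
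$$
\|\cL_{s,\rho}^{3n}\|_{(t)}\ll|t|^{-c}.
$$

If $C_3$ is large, this holds with the same $N=3n$ for all $s=P+it'$ with $|t'-t|\leqslant1$. On the disc $|s-P-it|\leqslant1$, the operator $\cL_{s,\rho}^N$ is holomorphic in $s$ and has norm at most $|t|^C$. Apply the two-constants theorem on each of the two half-discs. It shows that the norm is $O(|t|^{-c/2})$ in a fixed neighbourhood of the centre. This proves the first bound, and the second follows from the Neumann series.
\end{proof}

\section{Proof of Theorem \ref{thm:region}}\label{sec:region}

\subsection{A priori estimate}
In this subsection and the next, $|t|\leqslant T_0$ and $\cL=\cL_{P+it,\rho}$. Put $U(y)=e^{-it\tau(y)}\rho(g(y))^{-1}$, which is unitary, and define
$$
D_f(y)=U(y)f(y)-f(\sigma y).
$$

\begin{lemma}[A priori estimate]\label{lem:apriori}
Let $\|f\|_\infty=1$ and $\eta=\|f-\cL f\|_\theta$. Then
$$
\|D_f\|_{L^2}^2\leqslant2\eta,\qquad[f]+\|D_f\|_\infty\ll\sqrt\eta+\eta+|t| .
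$$
\end{lemma}

\begin{proof}
The first bound follows from the identity $\|D_f\|_{L^2}^2=2\Re\langle f-\cL f,f\rangle_{L^2}$.

Let $x,x'$ have the same first symbol. Since $\sum_ip(ix)=\sum_ip(ix')=1$, we have
\begin{multline*}
\cL f(x)-\cL f(x')=\sum_i\big(p(ix)-p(ix')\big)D_f(ix)\\
+\sum_ip(ix')\big(U(ix)f(ix)-U(ix')f(ix')\big).
\end{multline*}
Hence $[f]\leqslant\eta+C\|D_f\|_\infty+C|t|+\theta[f]$.

On a set where the first $j\geqslant2$ symbols are fixed, $D_f$ varies by $O(\theta^j([f]+|t|))$. Therefore
$$
\|D_f\|_\infty\leqslant C_j\|D_f\|_{L^2}+C\theta^j([f]+|t|).
$$
Choose $j$ large and combine the two inequalities.
\end{proof}

\subsection{Tensor powers and expansion}

\begin{prop}[Low-frequency estimate]\label{prop:low}
If $|t|\leqslant T_0$ and $\kappa(\rho)+t^2>0$, then $1-\cL$ is invertible and
$$
\|(1-\cL)^{-1}\|_\theta\ll\big(\kappa(\rho)+t^2\big)^{-1}.
$$
\end{prop}

\begin{proof}
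By \eqref{eq:LY}, the spectral radius of $\cL$ is at most $1$. If $1$ belongs to the spectrum, it is therefore an approximate eigenvalue. So it suffices to prove that
\begin{equation}\label{eq:coercive}
(\kappa(\rho)+t^2)\|f\|_\theta\ll\eta
\end{equation}
for $f$ and $\eta$ as in Lemma \ref{lem:apriori}. If $\eta\geqslant1$, this follows from that lemma. Assume $\eta<1$. Then $\|f\|_\theta\ll1$. Since $\|f\|_\infty=1$, the Gibbs property gives $\|f\|_{L^2}\gg1$.

We first show that $t^2\ll\eta$. We may assume that $t\neq0$ and $\eta\leqslant t^2$, so that $[f]\ll|t|$. Put $k=\lceil T_0/|t|\rceil$, so that $T_0\leqslant k|t|\leqslant2T_0$. Define
$$
\Psi\colon V\to V^{\otimes k},\qquad\Psi(v)=v^{\otimes k}/\|v\|^{k-1},\quad\Psi(0)=0 .
$$
This map preserves norms and is $k$-Lipschitz. It satisfies $\Psi(Uv)=U^{\otimes k}\Psi(v)$ for unitary $U$. Put $\tilde f=\Psi\circ f$ and $\wt\cL=\cL_{P+ikt,\rho^{\otimes k}}$. Then
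$$
\|\tilde f\|_\theta\leqslant1+k[f]\ll1,\qquad\|\tilde f\|_{L^2}=\|f\|_{L^2},
$$
and Jensen's inequality gives
$$
\|\tilde f-\wt\cL\tilde f\|_{L^2}\leqslant k\|D_f\|_{L^2}\leqslant k\sqrt{2\eta}.
$$
Proposition \ref{prop:high} applies to $\wt\cL$. Hence there is $n=O(1)$ with $\|\wt\cL^n\tilde f\|_\infty\leqslant\frac12\|f\|_{L^2}$. As $\wt\cL$ is a contraction of $L^2$,
$$
\tfrac12\|f\|_{L^2}\leqslant\|\tilde f-\wt\cL^n\tilde f\|_{L^2}\leqslant nk\sqrt{2\eta}.
$$
Thus $\eta\gg k^{-2}\gg t^2$, as claimed.

Lemma \ref{lem:apriori} now gives $[f]+\|D_f\|_\infty\ll\sqrt\eta$. For each symbol $i$, let $v_i$ be a value of $f$ on the sequences starting with $i$. We choose these values so that some $v_{i_0}$ is a unit vector. For every allowed transition $i\to j$,
$$
\|v_i-\rho(g(i,j))v_j\|\ll\sqrt\eta .
$$
So the function $(i,g)\mapsto\rho(g)v_i$ changes by $O(\sqrt\eta)$ along each edge of the graph in Lemma \ref{lem:connected}. For $g\in S$, that lemma provides a path from $(i_0,1)$ to $(i_0,g)$ that does not depend on $\rho$. It follows that $\|\rho(g)v_{i_0}-v_{i_0}\|\ll\sqrt\eta$. Hence $\kappa(\rho)\ll\eta$, and \eqref{eq:coercive} is proved.
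\end{proof}

For $|t|\leqslant T_0$ and $|\Re s-P|\leqslant1$ we have $\|\cL_{s,\rho}-\cL_{P+it,\rho}\|_\theta\ll|\Re s-P|$. Propositions \ref{prop:high} and \ref{prop:low} therefore give
\begin{equation}\label{eq:resolvent}
\|(1-\cL_{s,\rho})^{-1}\|_\theta\ll\frac{(2+|t|)^C}{\Delta(t,\rho)}\qquad\text{whenever }|\Re s-P|<c\,\Delta(t,\rho).
\end{equation}

\subsection{Finishing the proof of Theorem \ref{thm:region}}
For $\Re s>P$ put
$$
\mathcal D(s)=\sum_{n\geqslant1}\ \sum_{\sigma^nx=x}\tau(x)\,p_n(x)\,e^{-(s-P)\tau_n(x)}\tr\rho(g_n(x))^{-1}.
$$
This is the series for $-L_F'/L_F(s,\bar\rho)$, with periodic orbits of the shift in place of closed geodesics. Since $\kappa(\bar\rho)=\kappa(\rho)$, it is enough to prove the theorem for $\bar\rho$.

The two series differ only in the terms coming from closed geodesics that meet the boundary of a rectangle. By the Markov property, these geodesics lie in a proper closed invariant subset of $SM$. The equilibrium state of $F$ is unique and has full support, so the pressure of $F$ on this subset is less than $P$. The coding is bounded-to-one. The difference of the two series thus converges absolutely for $\Re s\geqslant P-c$, and is $O(\dim\rho)$ there.

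We continue $\mathcal D$ by Ruelle's telescoping argument \cite{Rue}, in the form used in \cite{PS}. For each admissible word $w$ choose a sequence $x_w$ starting with $w$, taking $x_w=www\cdots$ whenever this is admissible. Let $w^-$ be $w$ with its last symbol removed. For $n\geqslant|w|$, let $Q_{n,w}(x)\in\operatorname{End}(V)$ be the map $v\mapsto\cL_{s,\rho}^n(\tau1_wv)(x)$, where $1_w$ is the indicator function of the sequences starting with $w$. The $n$-th term of $\mathcal D(s)$ is
\begin{multline*}
\sum_{|w|=n}\tr Q_{n,w}(x_w)=\sum_{|w|=1}\tr Q_{n,w}(x_w)\\
+\sum_{m=2}^n\ \sum_{|w|=m}\tr\big(Q_{n,w}(x_w)-Q_{n,w}(x_{w^-})\big).
\end{multline*}
Summing over $n$ gives, for $\Re s>P$ close to $P$,
\begin{equation}\label{eq:ruelle}
\mathcal D(s)=\sum_{|w|=1}\tr Q_w(x_w)+\sum_{m\geqslant2}\ \sum_{|w|=m}\tr\big(Q_w(x_w)-Q_w(x_{w^-})\big),
\end{equation}
where $Q_w(x)v=\big((1-\cL_{s,\rho})^{-1}\cL_{s,\rho}^{|w|}(\tau1_wv)\big)(x)$.

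For $|w|=m$ and a unit vector $v$, the function $\cL_{s,\rho}^m(\tau1_wv)$ involves a single inverse branch. The Gibbs property gives
$$
\|\cL_{s,\rho}^m(\tau1_wv)\|_\theta\ll(1+|t|)\,e^{Cm|\Re s-P|}\mu[w].
$$
The sequences $x_w$ and $x_{w^-}$ share $m-1$ symbols. By \eqref{eq:resolvent}, the $m$-th term of \eqref{eq:ruelle} is therefore
$$
\ll\dim\rho\cdot\frac{(2+|t|)^C}{\Delta(t,\rho)}\,\big(\theta e^{C|\Re s-P|}\big)^m .
$$
For small $c$, the series \eqref{eq:ruelle} thus converges locally uniformly on the set $|\Re s-P|<c\Delta(t,\rho)$, and satisfies the required bound there. For $\Re s\geqslant P+c\Delta(t,\rho)$ the bound follows from the trivial estimate
$$
|\mathcal D(s)|\ll\dim\rho\cdot\big(1+(\Re s-P)^{-1}\big).
$$
The region in Theorem \ref{thm:region} is simply connected. Integrating the logarithmic derivative gives a holomorphic continuation of $L_F$ without zeros. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:count}

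From now on $F=0$, so that $P=h$, and we write $L(s,\rho)=L_0(s,\rho)$.

\subsection{Twisted counting functions}
Put
$$
\psi(T,\rho)=\sum_{j\geqslant1}\ \sum_{j\ell(\gamma)\leqslant T}\ell(\gamma)\tr\rho(\gamma^j).
$$

\begin{lemma}\label{lem:psi}
For $T\geqslant1$ we have $\psi(T,\mathbf 1)=e^{hT}/h+O(e^{(h-c)T})$. If $\kappa=\kappa(\rho)>0$, then
$$
\psi(T,\rho)\ll\dim\rho\cdot\kappa^{-1}e^{(h-c\kappa)T}.
$$
\end{lemma}

\begin{proof}
The function $\zeta_M$ is meromorphic near $s=h$, with a simple pole there \cite{PP}. Together with Theorem \ref{thm:region}, this shows that $-\zeta_M'/\zeta_M(s)-(s-h)^{-1}$ is holomorphic and polynomially bounded in a half-plane $\Re s\geqslant h-c$. For $\kappa>0$ we have $\Delta(t,\rho)\geqslant\kappa/4$, so
$$
L'/L(s,\rho)\ll\dim\rho\cdot\kappa^{-1}(2+|t|)^C\qquad\text{for }\Re s\geqslant h-c\kappa .
$$

Let $\psi_\delta$ be the convolution of $\psi$, in the variable $T$, with a smooth probability density supported in $[-\delta,\delta]$, obtained by rescaling a fixed one. Laplace inversion and a shift of contour give
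\begin{align*}
\psi_\delta(T,\mathbf1)&=(1+O(\delta))\,e^{hT}/h+O(\delta^{-C}e^{(h-c)T}),\\
\psi_\delta(T,\rho)&\ll\dim\rho\cdot\kappa^{-1}\delta^{-C}e^{(h-c\kappa)T}.
\end{align*}
Since $\psi(\cdot,\mathbf1)$ is monotone, the first claim follows on taking $\delta=e^{-c'T}$ with $c'$ small. The first claim in turn implies that
\begin{align*}
|\psi(T,\rho)-\psi_\delta(T,\rho)|&\leqslant\dim\rho\cdot\big(\psi(T+\delta,\mathbf1)-\psi(T-\delta,\mathbf1)\big)\\
&\ll\dim\rho\cdot\big(\delta e^{hT}+e^{(h-c)T}\big).
\end{align*}
Taking $\delta=e^{-c'\kappa T}$ proves the second claim.
\end{proof}

\subsection{From eigenvalues to representations}
Let $M'=\Gamma'\backslash\wt M$ have degree $n>1$; the case $n=1$ needs only the first part of Lemma \ref{lem:psi}. Let $\rho_0$ be the representation of $\Gamma$ on the functions on $\Gamma/\Gamma'$ with sum zero. We need the easy half of the theorem of Brooks and Burger:
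\begin{equation}\label{eq:brooks}
\lambda_1(M')\ll\kappa(\rho_0).
\end{equation}
To see this, fix $\chi\in C_c^\infty(\wt M)$ with $\sum_{g\in\Gamma}\chi(g^{-1}x)=1$. Let $v$ be a unit vector attaining the minimum in $\kappa(\rho_0)$. The equivariant function
$$
\phi(x)=\sum_{g\in\Gamma}\chi(g^{-1}x)\,\rho_0(g)v
$$
corresponds to a function on $M'$ with mean zero. On a fixed fundamental domain we have $\|\phi-v\|+\|\nabla\phi\|\ll\sqrt{\kappa(\rho_0)}$. If $\kappa(\rho_0)$ is small, the Rayleigh quotient of $\phi$ gives \eqref{eq:brooks}. Otherwise \eqref{eq:brooks} follows from $\lambda_1(M')\leqslant\lambda_1(M)$.

\subsection{Finishing the proofs}
The primitive closed geodesics on $M'$ above $\gamma$ correspond to the cycles of $\gamma$ on $\Gamma/\Gamma'$. Hence
$$
\zeta_{M'}(s)=\zeta_M(s)\,L(s,\rho_0).
$$
The first assertion of Theorem \ref{thm:main} now follows from Theorem \ref{thm:region} and \eqref{eq:brooks}. The same identity shows that the function $\psi$ of $M'$ equals $\psi(T,\mathbf1)+\psi(T,\rho_0)$. By Lemma \ref{lem:psi}, this is
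$$
e^{hT}/h+O\big(n\lambda_1^{-1}e^{(h-c\lambda_1)T}\big).
$$
It is also at most $n\,\psi(T,\mathbf1)$, so the non-primitive geodesics on $M'$ contribute $O(nTe^{hT/2})$. Partial summation completes the proof of Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:cheb}]
Every non-trivial irreducible representation $\rho$ of $G$ occurs in $\rho_0$, so $\kappa(\rho)\gg\lambda_1$. Lemma \ref{lem:psi} and partial summation give
$$
\sum_{\ell(\gamma)\leqslant T}\tr\rho(\gamma)\ll\dim\rho\cdot\lambda_1^{-1}e^{(h-c\lambda_1)T}.
$$
Insert this into the expansion
$$
1_{\mathcal C}=\frac{|\mathcal C|}{|G|}\sum_\rho\overline{\tr\rho(\mathcal C)}\,\tr\rho ,
$$
and use $\sum_\rho(\dim\rho)^2=|G|$. This proves the asymptotic formula. Cheeger's inequality gives $\lambda_1\gg|G|^{-2}$. The main term therefore exceeds the error term at $T=C\lambda_1^{-1}\log(2|G|)$, for $C$ large.
\end{proof}

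\end{document}
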